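\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newcommand{\hd}{\operatorname{\overline{div}}}
\newcommand{\hn}{\bar\nabla}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\av}[1]{\bigl\langle #1\bigr\rangle}

\begin{document}
\title[Cross curvature flow under pointwise pinching]
{Convergence of the Cross Curvature Flow under Pointwise Negative Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $\varepsilon_0>0$ with the following property. If a closed Riemannian $3$-manifold is negatively curved, and at each point its sectional curvatures differ by a factor of at most $1+\varepsilon_0$, then its normalized cross curvature flow is immortal and converges exponentially to a hyperbolic metric. The curvatures at different points need not be comparable. Nothing is assumed about volume, diameter, injectivity radius or derivatives of curvature, and the existence of a hyperbolic metric is part of the conclusion.
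\end{abstract}

\maketitle

Since Perelman's work, one knows that every closed negatively curved $3$-manifold is hyperbolic. That proof passes through Ricci flow with surgery and does not keep track of the sign of the curvature. Chow and Hamilton \cite{CH} introduced the cross curvature flow (\textsc{xcf}) as a more direct route. They conjectured that, after normalization, it carries every negatively curved metric on a closed manifold $\M^3$ to a hyperbolic one. In higher dimensions no flow can do this even for arbitrarily well pinched metrics, by the examples of Gromov and Thurston \cite{GT}.

Chow and Hamilton found two monotone integrals, and Buckland \cite{Buck} proved short-time existence. Knopf and Young \cite{KY} proved convergence for data in a $C^{2+\rho}$ neighborhood of a given hyperbolic metric; the size of the neighborhood depends on that metric. Andrews, Chen, Fang, and McCoy \cite{ACFM} obtained convergence when the universal cover embeds isometrically in Minkowski space, which is an overdetermined condition. DeBlois, Knopf, and Young \cite{DKY} treated symmetric metrics on a solid torus. Bryan, Ivaki, and Scheuer \cite{BIS} survey these results and list the conjecture as open.\footnote{The earlier preprint \cite{Liao} announces the conjecture. Its maximum principle argument treats $\nabla_iP_{jl}\nabla_jP_{il}$ as a square, but this expression has no sign. We make no use of it.} Related theorems for almost hyperbolic metrics were proved by Ye \cite{Ye}, using Ricci flow, and by Hamenst\"adt and J\"ackel \cite{HJ}, who extend an elliptic method of Tian. They require the curvature to be near one constant, and impose further smallness conditions of a global nature.

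\bigskip

In this paper we prove the Chow--Hamilton conjecture for all smooth metrics that are \emph{pointwise} $(1+\varepsilon_0)$-pinched, where $\varepsilon_0>0$ is an absolute constant. (See Theorem~\ref{main}.) For smooth data, this replaces the neighborhood in \cite{KY} by a scale-free algebraic condition on the curvature which is the same on every manifold. The proof does not use geometrization. We do not compute $\varepsilon_0$, and we do not settle the conjecture without pinching.

The main obstacle is that pinching has no local tendency to improve. The metrics
\begin{equation}\label{sol}
dr^2+e^{2\lambda r}dx_1^2+e^{2r/\lambda}dx_2^2\qquad(\lambda>0)
\end{equation}
on $\mathbb R^3$ evolve by diffeomorphisms under the normalized flow, and are as pinched as one likes. An estimate uniform in time must therefore lose nothing at all on this family. We construct a functional on the universal cover which has this property, and whose dissipation measures the distance from the family. A second difficulty is that regions of small curvature remain almost motionless, and rough at their own scale, long after other regions have begun to evolve. We handle this by assigning an age to each point.

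Pairing a conjugate heat equation with a Fisher information is an idea of Perelman \cite{Per}. Exponentially weighted $L^2$ norms are used in \cite{HJ}, and nondecaying deformations of cusps are central in Bamler's work on Ricci flow \cite{Bam}. As in \cite{KY}, coercivity comes ultimately from Koiso's Bochner formula \cite{Koiso}.

\bigskip

In \S1 we prove scale-invariant derivative estimates and define the age. In \S2 we construct a vector field that plays the role of $\partial_r$ in (\ref{sol}). The monotonicity formula occupies \S3. Long-time existence is proved in \S4 and convergence in \S5. The appendix contains a calculation for warped products.

\section{Basic estimates}

Let $P=\operatorname{Rc}-\frac12Rg$ be the Einstein tensor. Then $\dv P=0$, and for a unit vector $e$ the sectional curvature of $e^\perp$ is $-P(e,e)$. We call $g$ \emph{pointwise $(1+\varepsilon)$-pinched} if $P>0$ and, at each point, the ratio of any two eigenvalues of $P$ is at most $1+\varepsilon$. Write $\cof P=(\det P)P^{-1}$. Then \textsc{xcf} is the equation $\partial\tilde g/\partial\tilde t=2\cof P(\tilde g)$. It has a unique smooth short-time solution for each smooth negatively curved metric $g_0$ on a closed manifold \cite{Buck}. We use the normalization of \cite{KY},
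\begin{equation}\label{flow}
\partial_tg=2k,\qquad k=\cof P-g.
\end{equation}
Its solution with initial value $g_0$ is $e^{-2t}\tilde g((e^{4t}-1)/4)$. It is more convenient to study
\[
g(t)=e^{-2t}\tilde g(e^{4t}/4),
\]
which solves (\ref{flow}) on an interval $(-\infty,T)$.

Chow and Hamilton \cite[\S3]{CH} show that under \textsc{xcf},
\[
\partial_{\tilde t}P^{ij}=\nabla_n\nabla_l(P^{nl}P^{ij}-P^{in}P^{jl})-(\det P)g^{ij}-(\tr\cof P)P^{ij}.
\]
The Ricci identity gives $P^{jl}\nabla_n\nabla_lP^{in}=3(\det P)g^{ij}-(\tr\cof P)P^{ij}$. Let $\Box=P^{ij}\nabla_i\nabla_j$, and let $\nabla_t$ be the time derivative in an evolving orthonormal frame. Then under (\ref{flow}),
\begin{equation}\label{evol}
(\nabla_t-\Box)P_{ij}=-\nabla_nP_{il}\nabla_lP_{jn}+2P_{ij}-2(\det P)g_{ij}.
\end{equation}

Set $u=P-g$, $\kappa=(\det P)^{1/3}$, $\ell=\log\kappa$, $\hat P=P/\kappa$, and
\[
w_0=|\hat P-g|,\qquad w_j=\kappa^{j/2-1}|\nabla^jP|\quad(j\ge1).
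\]
Through the end of \S3 we assume that
\begin{equation}\label{hyp}
w_0\le\delta\quad\text{on }\M^3\times(-\infty,t_1],
\end{equation}
where $\delta$ is smaller than a suitable absolute constant. The positive constants $c$ and $C$, and those implied by $O(\cdot)$, depend at most on the number of derivatives involved.

\begin{lemma}\label{deriv}
One has $w_j\le C_j\delta$ for all $j$, $\kappa\le1+C\delta^2$, and
\begin{gather}
(\partial_t-\Box)w_0^2\le C_0\kappa^2w_0^2,\label{w0}\\
(\partial_t-\Box)\ell=2(1-\kappa^2)+O(\delta^2),\qquad
\partial_t\ell=2(1-\kappa^2)+O(\delta).\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
We use Bernstein's method. As $t\to-\infty$, the functions $\kappa,w_1,w_2,\dots$ tend uniformly to zero. Work on the maximal interval where $w_1,w_2\le1$. The Bianchi identity reads $\hat P\nabla\ell=-\dv\hat P$, so $|\nabla P|\le C\kappa|\nabla\hat P|$. Since $\hat P$ is homogeneous of degree zero in $P$, equation (\ref{evol}) and the chain rule give
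\begin{align*}
(\partial_t-\Box)w_0^2&\le-cw_1^2+C_0\kappa^2w_0^2,\\
(\partial_t-\Box)\ell&=2-2\kappa^2(1+O(w_0^2))+O(w_1^2).
\end{align*}
In particular $\kappa\le C$. Differentiating (\ref{evol}) gives
\begin{multline*}
(\nabla_t-\Box)\nabla^jP=(j+2)\nabla^jP+\sum_{i=1}^{j+1}\nabla^iP*\nabla^{j+2-i}P\\
+\sum_{i_1+i_2+i_3=j}\nabla^{i_1}P*\nabla^{i_2}P*\nabla^{i_3}P.
\end{multline*}
If $j\ge1$ and $w_i\le C_i\delta$ for $i<j$, it follows that
\[
(\partial_t-\Box)w_j^2\le-cw_{j+1}^2+C_j(w_j^2+\delta^2).
\]
For large $A_j$, the function $G=w_j^2+A_jw_{j-1}^2$ thus satisfies $(\partial_t-\Box)G\le-G+C_j\delta^2$. Hence $w_j\le C_j\delta$. This improves the bound $w_1,w_2\le1$, which therefore holds up to time $t_1$. The remaining assertions follow, since $\Box\ell=O(w_2+w_1^2)$.
\end{proof}

Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Define the \emph{age}
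\[
\alpha(x,t)=\kappa(x,t)^2+\int_{-\infty}^t\zeta\bigl(4\kappa(x,t')-1\bigr)\,dt',
\]
and put $\alpha_0=2|\log\delta|$. We call $\{\alpha_0\le\alpha\le\alpha_0+1\}$ the \emph{layer}. Let $A=C_0+1$, and assume from now on that the initial metric satisfies
\begin{equation}\label{init}
w_0(g_0)<\delta^{1+4A}.
\end{equation}

\begin{lemma}\label{age}
\begin{enumerate}
\item[(a)] One has $\frac34\kappa^2\le\partial_t\alpha\le2+C\delta$. Where $\alpha\le2\alpha_0$, one also has $\kappa^{1/2}|\nabla\alpha|+\kappa|\nabla^2\alpha|\le C\delta\kappa^2$.
\item[(b)] Where $\alpha\ge\alpha_0/2$, one has $|\nabla^ju|\le C_j\delta$ for all $j\ge0$.
\item[(c)] Everywhere $w_0\le\delta e^{A(\alpha-2\alpha_0)}$. On the layer, $|u|\le C\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $\partial_t\alpha$ follow from (\ref{ell}). That equation also shows that, at a fixed point, $\kappa$ crosses $[\frac14,\frac12]$ only once and in bounded time. From the moment $\kappa=\frac14$ onward, it gives $|\ell|\le C(\delta+e^{-\alpha})$. This proves (b).

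From the same moment, $|k|\le C(\delta+e^{-\alpha})$ and $|\nabla k|\le C\delta$. So the metric and connection at the point change by bounded amounts until $\alpha=2\alpha_0$. The spatial derivatives of $\zeta(4\kappa-1)$ are $O(\delta)$ and vanish except during the crossing. This proves (a).

By (a), $\delta^2e^{2A(\alpha-2\alpha_0)}$ is a supersolution of (\ref{w0}) on $\{\alpha\le2\alpha_0\}$. It dominates $w_0^2$ where $\alpha\ge2\alpha_0$ by (\ref{hyp}), and at very early times by (\ref{init}). This gives the first part of (c).

Finally, choose an absolute constant $\alpha_*$ so that $\kappa\ge\frac12$ where $\alpha\ge\alpha_*$. There $2(1-\kappa^2)=-b\ell$ with $b\ge2.1$. By (a), the maximum principle on $\{\alpha_*\le\alpha\le2\alpha_0\}$ gives $|\ell|\le C(\delta^2+e^{-\alpha}+e^{\alpha-2\alpha_0})$. So both $\ell$ and $w_0$ are $O(\delta^2)$ on the layer.
\end{proof}

\section{An almost radial vector field}

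We pass to the universal cover $\widetilde\M$. We restrict time to $[t_0,t_1]$, where $t_0\le t_1-1$ is so early that $\alpha(\cdot,t_0)<1$.

Given a unit vector field $e$, call $e^\perp$ \emph{horizontal}, and let $D$ be the induced connection on horizontal tensors. Write $Z'=D_eZ$. Let $\hn$ be the horizontal part of $D$ and $\hd$ the corresponding divergence. Let $U$ be the symmetric horizontal part of $\nabla e$, so that $H=\tr U=\dv e$. Let $V$ be the horizontal part of $\partial_t(e^\flat)$. Decompose $P$ into the function $a=P(e,e)$, the horizontal part $p$ of $P(e,\cdot)$, and the horizontal block $\Pi$. Put $K=\det U-a$.

Suppose first that $de^\flat=0$, so that locally $e=\nabla r$. Then $\hn$ is the Levi-Civita connection of the level surfaces, whose Gauss curvature is $K$. The Riccati equation, the Bianchi identity, and the time derivative of $|\nabla r|^2=1$ give
\begin{equation}\label{ric}
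U'+U^2=\cof\Pi,\qquad K'+HK=\hd p,\qquad V'+UV=\hn\bigl(k(e,e)\bigr).
\end{equation}
For a horizontal tensor $Z$ one has
\begin{equation}\label{comm}
\hn_i(Z')=(\hn Z)_i'+U_{ij}\hn_jZ+p*Z,
\end{equation}
where the last term is absent for functions.

Let $\upsilon$ be the least eigenvalue of $U$, and suppose $\upsilon>0$. Differentiating (\ref{ric}) shows that each spatial derivative $Z$ of $U$, and then each space-time derivative $Z$ of $V$, satisfies a damped inequality $|Z|'\le-\upsilon|Z|+\cdots$. The omitted terms are controlled by derivatives of curvature and by quantities treated earlier. Thus a positive lower bound for $\upsilon$ leads by induction to bounds for all derivatives of $e$. Where $u$ and $U-I$ are small, the first of these inequalities read
\begin{equation}\label{damp}
(|Z|^2)'\le-|Z|^2+C(|p|^2+|D\Pi|^2),\qquad Z=DU\text{ or }Z=V.
\end{equation}

We would like $e$ to be the gradient of a Busemann function. But its integral curves may come from regions of tiny curvature, where the damping is not uniform. The next lemma provides a substitute.

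\begin{lemma}\label{field}
On $\Omega=\{\alpha>\alpha_0-5\}$ there are smooth unit vector fields $e,e_0$ and a measurable function $0\le\beta\le\delta$ such that:
\begin{enumerate}
\item[(a)] each space-time derivative of $e$ is $O(1)$, and $|U-I|+|DU|+|V|\le C\delta$;
\item[(b)] $de^\flat$ and each of its space-time derivatives is $O(\beta^3)$;
\item[(c)] $|e-e_0|+|\dv e_0-2|\le C\delta$, and $e_0(\beta)=-\beta/40$ along each integral curve of $e_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the gradients of the $g(t)$-distances from a sequence of points tending to infinity. Since $\M^3$ is compact and negatively curved, the damped inequalities bound all their derivatives, with constants depending on the solution. So a subsequence converges smoothly to a field $e_0=\nabla r$ on $\widetilde\M\times[t_0,t_1]$ with bounded derivatives, $\inf\upsilon>0$, and $\nabla e_0\le2$.

For this field, $\upsilon'+\upsilon^2\ge\kappa/2$ almost everywhere on each integral curve. Lemma~\ref{deriv} gives $|\hn(k(e_0,e_0))|\le C\delta\kappa$. By (\ref{ric}), the bounded function $y=|V|-2C\delta\upsilon$ satisfies $y'\le-\upsilon y$ along complete lines. Hence $y\le0$. Next, an integral curve through a point with $\alpha\ge\alpha_0-30$ stays in $\{\alpha\ge\alpha_0/2\}$ for a length at least $c/\delta$ in both directions. The Riccati equation and the bound on $V$ therefore give
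\begin{equation}\label{e0}
|\nabla e_0-(g-e_0\otimes e_0)|+|\partial_te_0|\le C\delta
\quad\text{where }\alpha\ge\alpha_0-30.
\end{equation}

Let $\gamma_{x,t}$ be the $g(t)$-geodesic ray from $x$ with velocity $-e_0$. Let $S(x,t)\le\infty$ be the length after which it first meets $\{\alpha\le\alpha_0-10\}$. On $\Omega$ we have $S\ge c/\delta$. Put $\beta=\delta e^{-S/40}$. Then $e_0(\beta)=-\beta/40$ and $e^{-S/10}\le\beta^3$.

Cover $\Omega$, with bounded overlap, by space-time cylinders $Q_i$ of radius and half-height $1$ centered at points $(x_i,\tau_i)\in\Omega$. Choose a subordinate partition of unity $\{\eta_i\}$ with bounded derivatives. Let $\gamma_i=\gamma_{x_i,\tau_i}$ first meet $\{\alpha\le\alpha_0-20\}$ at $y_i=\gamma_i(S_i)$. Let $e_i$ be the gradient of the $g(t)$-distance from $y_i$. If $S_i=\infty$, let $e_i=e_0$.

Let $(x,t)$ lie in the doubled cylinder $2Q_i$. As long as $\gamma_{x,t}$ is within bounded distance of $\gamma_i([0,S_i])$, its velocity is $-e_0(\cdot,\tau_i)+O(\delta)$ by (\ref{e0}). In that region, the flow of $-e_0(\cdot,\tau_i)$ contracts distances along the level sets of $r(\cdot,\tau_i)$ at rate at least $\frac12$. So $\gamma_{x,t}$ stays within distance $C$ of $\gamma_i$, and passes within distance $C$ of $y_i$ after a length between $S_i/2$ and $2S_i$. By Lemma~\ref{age}(a), it follows that $S(x,t)\le2S_i$.

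By convexity of distance, the geodesics from $x$ to points within distance $C$ of $y_i$ also stay near $\gamma_i$, hence in $\{\alpha\ge\alpha_0-30\}$. Rauch's theorem then gives $|e_i-e_0|\le Ce^{-S_i/4}$ on $2Q_i$. Moreover, the Riccati equation and the damped inequalities along these geodesics, started at distance $1$ from $y_i$, show that $e_i$ satisfies (a) on $2Q_i$. When $S_i=\infty$, the same follows by integrating along the whole ray.

By interpolation, each derivative of $e_i-e_j$ is $O(e^{-\min(S_i,S_j)/5})=O(e^{-S/10})$ on $Q_i\cap Q_j$. Since $de_i^\flat=0$, the unit field $e$ in the direction of $\sum\eta_ie_i$ has the required properties.
\end{proof}

From now on the notation refers to this field $e$. By (b), the identities (\ref{ric}) and their derivatives hold up to $O(\beta^3)$. The rule (\ref{comm}) and the rule for commuting horizontal derivatives hold up to operators of order at most one whose coefficients, together with their derivatives, are $O(\beta^3)$.

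Let $s=a-\kappa$, and let $m$ be the trace-free part of $\Pi$. Then $(s,p,m,\ell)$ are coordinates for $P$ near $g$. We measure the distance from the family (\ref{sol}) by
\begin{align*}
\E_0^2&=s^2+|p|^2+\ell^2+|Ds|^2+|Dp|^2+|D\ell|^2+|Dm|^2,\\
\E^2&=\E_0^2+|DU|^2+|V|^2+\beta^2.
\end{align*}
Note that $m$ itself does not appear. We have $\E\le C\delta$. The quantities $Da$, $D\Pi$, $u(e,\cdot)$, $\det\Pi-1$ and $k(e,\cdot)$ are $O(\E_0)$, and so $\partial_te=O(\E)$. Put
\[
z=\log\det U,\qquad \hat U=e^{-z/2}U,\qquad F=(\tr\hat U)^2-4.
\]
Then $0\le F\le C\delta^2$ and $|DF|\le C\delta\E$. By (\ref{ric}),
\begin{equation}\label{Xi}
\Xi:=(z,\,U',\,U'',\,K,\,K',\,p,\,p',\,\hn p,\,\hn a,\,\hn\Pi)=O(\E).
\end{equation}

\section{A monotonicity formula}

Let $\chi=\zeta(\alpha-\alpha_0)^4$ and $\chi_1=\zeta(\alpha-\alpha_0+2)$. Define an elliptic operator on $\widetilde\M$ by
\[
\mathcal L\varphi=\chi_1\bigl(\Delta\varphi+(F\varphi')'\bigr)+(1-\chi_1)\Box\varphi.
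\]
Let $d\nu=\phi\,d\mu$ solve the conjugate equation backward from $t_1$, so that
\begin{equation}\label{conj}
\frac d{dt}\int\varphi\,d\nu=\int(\partial_t-\mathcal L)\varphi\,d\nu.
\end{equation}
As final data we take $\phi=\psi^2+\eta\phi_*$. Here $\psi\in C_c^\infty$, $\eta>0$, and $\phi_*=\exp(-3\sqrt{1+\rho^2})$, with $\rho$ the $g(t_1)$-distance from a point. The function $\phi_*$ is integrable, and $\phi/\phi_*$ solves a uniformly parabolic linear equation with bounded smooth coefficients. So on $[t_0,t_1]$ this quotient lies between positive constants and has bounded derivatives. These bounds depend on the solution and serve only to justify integration by parts. The mass $\nu(\widetilde\M)$ is constant.

Let $\mathfrak m(t)$ be the $\nu$-measure of the layer. Choose a smooth concave nondecreasing function $G$ with $G(\alpha)=\alpha$ for $\alpha\le\alpha_0+1$, and constant for $\alpha\ge\alpha_0+2$. By Lemma~\ref{age}(a), $(\partial_t-\mathcal L)G(\alpha)$ is nonnegative, and at least $\frac14$ on the layer. Thus (\ref{conj}) gives
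\begin{equation}\label{layer}
\int_{t_0}^{t_1}\mathfrak m\,dt\le C|\log\delta|\,\nu(\widetilde\M).
\end{equation}

Write $\av\varphi=\int\chi\varphi\,d\nu$ and
\begin{gather*}
f=-\log\phi,\qquad\theta=f'-H,\qquad Y=\hn f,\\
\Theta^2=|D\theta|^2+|\hn Y|^2+\theta^4+|Y|^2+|Y|^4.
\end{gather*}
The term $\theta^2$ is absent because we cannot control it. The rules for integration by parts are
\begin{equation}\label{ibp}
\av{\varphi'}=\av{\theta\varphi},\qquad\av{\hd Z}=\av{Z\cdot Y}.
\end{equation}
Two kinds of terms are omitted in (\ref{ibp}) and in the computations below. We estimate them here.

\begin{enumerate}
\item[(i)] Integrating the divergence of a vector field $Z$ leaves a remainder of size $\int|\nabla\chi||Z|\,d\nu$. In Lemma~\ref{fisher}, each such field satisfies $|Z|\le C(1+\Theta)^{3/2}$. Since $|\nabla\chi|\le C\delta\chi^{3/4}$, the remainder is at most $C\delta(\av{\Theta^2}+\mathfrak m)$. After Lemma~\ref{fisher}, each such field satisfies $|Z|\le C\delta^2(1+|\theta|)$, and the remainder is at most $C\delta^3(\av{\Theta^2}+\mathfrak m)$.
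\item[(ii)] The errors caused by $de^\flat\neq0$ involve at most two derivatives of $f$. Since $|\nabla f|^2+|\nabla^2f|\le C(1+\Theta)$, they are $O(\beta^3(1+\Theta)^2)=O(\delta\E^2+\delta^3\Theta^2)$.
\end{enumerate}

\begin{lemma}\label{fisher}
The quantity $\mathcal I=\av{\theta^2+7|Y|^2}$ satisfies
\[
\frac{d\mathcal I}{dt}\ge c\av{\Theta^2}-C\av{\E^2}-C\delta\mathfrak m.
\]
\end{lemma}

\begin{proof}
In this proof, $\simeq$ and $\lesssim$ allow an error $C\av{\delta\Theta^2+\E\Theta+\E^2}+C\delta\mathfrak m$. Note that $|\theta|\E\le\E+C\delta\Theta$. Let
\[
W=\omega e+Y,\qquad\omega=H+(1+F)\theta,
\]
and let a dot denote $-\partial_t+\operatorname{Lie}_W$. Near the support of $\chi$, equation (\ref{conj}) says that $\dot\nu=0$. Since $\partial_t\chi\ge0$, we have
\[
-\frac{d\mathcal I}{dt}\lesssim\av{(\theta^2+7|Y|^2)^{\textstyle\cdot}}.
\]
Also $D\omega=D\theta+O(\delta\Theta+\E)$, and (\ref{comm}) gives $Y'=\hn\theta-Y+O(\delta\Theta+\E)$.

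Differentiating $\operatorname{Lie}_e\nu=-\theta\nu$ gives $\operatorname{Lie}_{\dot e}\nu=-\dot\theta\nu$, where $\dot e=-\partial_te-\omega'e+UY-Y'$. Hence
\begin{equation}\label{F1}
\av{\theta\dot\theta}\simeq\av{\dot e(\theta)}\simeq\av{-|D\theta|^2+2Y\cdot\hn\theta}.
\end{equation}

Next, $\dot f=\omega'+H\omega+\hd Y-\tr k$. Differentiating $|Y|^2=\min_{\xi\in\mathbb R}|df-\xi e^\flat|^2$ gives
\[
\tfrac12(|Y|^2)^{\textstyle\cdot}=Y(\dot f)-f'\bigl(Y(\omega)-V\cdot Y\bigr)+k(Y,Y)-\omega U(Y,Y)-\tfrac12Y(|Y|^2).
\]
The terms $\omega Y(H)$, $Y(\tr k)$, $f'V\cdot Y$ and $k(Y,Y)$ are allowed errors. So
\begin{multline*}
\tfrac12\av{(|Y|^2)^{\textstyle\cdot}}\simeq\av{Y(\omega')-\theta Y(\omega)}\\
+\av{Y(\hd Y)-\tfrac12Y(|Y|^2)}-\av{(2+\theta)|Y|^2}.
\end{multline*}
By (\ref{comm}) and (\ref{ibp}), the first term on the right is
\[
\av{(UY-Y')\cdot\hn\omega}\simeq\av{2Y\cdot\hn\theta-|\hn\theta|^2}.
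\]
By the horizontal Bochner formula, the second is $-\av{|\hn Y|^2+K|Y|^2}$. Applying (\ref{ibp}) to $|Y|^2$ gives
\begin{equation}\label{F2}
\av{(2+\theta)|Y|^2}\simeq\av{2Y\cdot\hn\theta}.
\end{equation}
Therefore
\begin{equation}\label{F3}
\tfrac12\av{(|Y|^2)^{\textstyle\cdot}}\simeq-\av{|\hn\theta|^2+|\hn Y|^2}.
\end{equation}

Put $J=\av{|D\theta|^2+|\hn Y|^2}$. Applying (\ref{ibp}) to $\theta^3$ and $|Y|^2Y$ gives $\av{\theta^4}\lesssim9\av{\theta'^2}$ and $\av{|Y|^4}\lesssim12\av{|\hn Y|^2}$. Then (\ref{F2}) gives
\[
\av{|Y|^2}\lesssim\av{2|\hn\theta|^2+\tfrac14\theta^4+\tfrac14|Y|^4}\lesssim3J.
\]
In particular $\av{\Theta^2}\lesssim CJ$. Since $2Y\cdot\hn\theta\le\frac16|Y|^2+6|\hn\theta|^2$, equations (\ref{F1}) and (\ref{F3}) yield $-d\mathcal I/dt\lesssim-J$. Young's inequality absorbs the errors.
\end{proof}

We now define the curvature quantity to be averaged:
\[
\N=5\tr\hat P-4\tr\hat P^{-1}-3+\Lambda\ell^2,
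\]
where $\Lambda\ge1$ is an absolute constant fixed in Lemma~\ref{coercive}. If $u^\circ$ is the trace-free part of $u$, then $\N=\frac12|u^\circ|^2+\Lambda\ell^2+O(|u|^3)$. So $\N$ is comparable to $|u|^2$ on $\Omega$. The coefficients $5$ and $4$ produce an essential cancellation in the appendix.

Write $B_1\preceq B_2$ if
\[
\av{B_1-B_2}\le C\av{\delta\E^2+|\theta|\E^2+\delta\Theta\E+\delta^3\Theta^2}+C\delta^3\mathfrak m,
\]
and $B_1\equiv B_2$ if also $B_2\preceq B_1$. Call a horizontal tensor or function $b$ a \emph{small coefficient} if $|b|\le C\delta^2$ and $|Db|\le C\delta\E$. If $b$ is small and $Z$ is a function with $Z,Z'=O(\E)$, then
\begin{equation}\label{small}
b\cdot\hn p\equiv0,\qquad bZ''\equiv\theta bZ'\equiv0,\qquad bK'\equiv0,\qquad bK\equiv0.
\end{equation}
The first two relations follow from (\ref{ibp}), since $\av{\theta bZ'}=\av{(\theta^2-\theta')bZ-\theta b'Z}$. In the same way $\theta b\hd p\equiv0$. Then (\ref{ric}) gives
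\[
bK'\equiv\theta bK=\theta\,\frac bH(\hd p-K')\equiv0,
\qquad
bK=\frac bH(\hd p-K')\equiv0.
\]

\begin{lemma}\label{normal}
One has $(\partial_t-\mathcal L)\N\equiv-\mathcal B-2\Lambda(4\ell^2+|D\ell|^2)$, where
\begin{align*}
\mathcal B&=\mathcal G+6s^2+6|p|^2-6p\cdot\hn s+6s\hd p-4m\cdot\hn p+4p\cdot\hd m,\\
\mathcal G&=|Dm|^2+\tfrac32|Ds|^2+2|Dp|^2.
\end{align*}
Moreover,
\begin{equation}\label{bianchi}
\begin{aligned}
s'+3s+\hd p&=-\ell'+O(\delta\E),\\
p'+3p+\hd m-\tfrac12\hn s&=-\hn\ell+O(\delta\E).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{evol}), $\mathcal Q=(\partial_t-\Box)\N$ is a smooth invariant function of $(P,\nabla P)$. Its Taylor expansion at $(g,0)$ begins with
\begin{equation}\label{Q2}
2|u^\circ|^2-|\nabla u^\circ|^2-2\Lambda(4\ell^2+|\nabla\ell|^2).
\end{equation}
Substitute $a=\det U-K$ and $\Pi=\cof(U'+U^2)$. Up to $O(\beta^3)$, this expresses $P$, $\nabla P$, $\mathcal Q$ and $\mathcal B$ as smooth $O(2)$-equivariant functions of $(\hat U,\Xi)$, which we regard as independent variables. At $\Xi=0$ they take their values on the metrics (\ref{sol}). In particular, $\mathcal Q$, $\mathcal B$, $\dv P$ and $\E_0$ vanish there.

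To first order at $(\hat U,\Xi)=(I,0)$, the blocks of $u^\circ$ are $s$, $p$, and $m-\frac s2I$. The blocks of $\nabla_eu^\circ$ are their derivatives along $e$. For horizontal indices,
\begin{align*}
\nabla_iu^\circ_{ee}&=\hn_is-2p_i,\\
\nabla_iu^\circ_{ej}&=\hn_ip_j+\tfrac32s\,g_{ij}-m_{ij},\\
\nabla_iu^\circ_{jl}&=\hn_im_{jl}-\tfrac12\hn_is\,g_{jl}+g_{ij}p_l+g_{il}p_j.
\end{align*}
Taking traces gives (\ref{bianchi}), because a smooth function that vanishes for $\Xi=0$ and has zero differential at $(I,0)$ is $O(\delta|\Xi|)$. Substituting in (\ref{Q2}), we find that the terms $|m|^2$ cancel and that
\[
\mathcal Q=-\mathcal B-2\Lambda(4\ell^2+|D\ell|^2)+\mathcal R.
\]
Here $\mathcal R$ vanishes for $\Xi=0$ and is of third order at $(I,0)$. So, up to $O(\delta\E^2)$, it is linear in $\Xi$, with coefficients that are smooth equivariant functions of $\hat U$ of second order at $I$. These are small coefficients.

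Invariance under $-I\in O(2)$ shows that $p,p',\hn a,\hn\Pi$ do not occur in this linear part. The part that is linear in $(z,U',U'')$ agrees with that of $\mathcal Q$. In a frame diagonalizing $\hat U$, reflection invariance shows that it involves only diagonal entries. It can therefore be computed on doubly warped products, which realize all diagonal values of $(U,U',U'')$. The result is (\ref{warp}) in the appendix. Hence
\[
\mathcal R=FF''+F(2-F)z''+b_1K+b_2K'+b_3\cdot\hn p+O(\delta\E^2)
\]
with small $b_i$. By (\ref{ibp}) and (\ref{small}), $\mathcal R\equiv FF''\equiv\theta FF'$.

On the support of $\chi$, we have $(\Box-\mathcal L)\N=\dv(u\nabla\N)-(F\N')'$. Since $\nabla\N=O(\delta\E)$ and $u(e,\cdot)=O(\E)$,
\[
\dv(u\nabla\N)\equiv u(f'e+Y,\nabla\N)\equiv0.
\]
Finally, $\N=F$ when $\Xi=0$. So (\ref{small}) applies to $Z=\N-F$ and gives $(F\N')'\equiv\theta F\N'\equiv\theta FF'$. This cancels $\mathcal R$.
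\end{proof}

The next lemma is a weighted form of Koiso's inequality.

\begin{lemma}\label{coercive}
If $\Lambda$ is a large enough absolute constant, then
\[
c\,\E^2\preceq\mathcal B+2\Lambda(4\ell^2+|D\ell|^2).
\]
\end{lemma}

\begin{proof}
Write $\sigma=\hn s$ and $n=\hd m$. By (\ref{ibp}) and the commutation rules,
\begin{gather*}
ss'\equiv p\cdot p'\equiv0,\qquad p\cdot\sigma\equiv-s\hd p,\qquad m\cdot\hn p\equiv-p\cdot n,\\
s'\hd p\equiv(p'-p)\cdot\sigma,\qquad m'\cdot\hn p\equiv(p'-p)\cdot n,\\
|\hn p|^2\equiv(\hd p)^2+(\operatorname{curl}p)^2,\qquad
|\hn m|^2\equiv2|n|^2-2K|m|^2\equiv2|n|^2.
\end{gather*}
The last step uses (\ref{small}) with $b=|m|^2$.

Now eliminate $\hd p$ and $n$ by (\ref{bianchi}). Up to and including (\ref{B2}), we omit terms bounded by a numerical multiple of $|D\ell|\E_0$. We obtain
\begin{gather*}
p\cdot\sigma\equiv3s^2,\qquad p'\cdot\sigma\equiv3s^2-s'^2,\qquad p\cdot n\equiv\tfrac32s^2-3|p|^2,\\
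(\hd p)^2\equiv s'^2+9s^2,\qquad 2m'\cdot\hn p\equiv6|p|^2-s'^2-2|p'|^2,\\
|\hn m|^2\equiv\tfrac12|\sigma|^2+2|p'|^2+2s'^2+18|p|^2-24s^2.
\end{gather*}
The first line gives
\begin{equation}\label{B1}
\mathcal B\equiv\mathcal G-18(s^2+|p|^2).
\end{equation}
The trace-free symmetric part of $\hn p$ has squared norm $\equiv\frac12|\hn p|^2$. Comparing it with $m'$, we get
\[
|m'|^2+2|\hn p|^2\succeq2m'\cdot\hn p+\tfrac32(\hd p)^2.
\]
Inserting this in (\ref{B1}) yields
\begin{equation}\label{B2}
\begin{aligned}
\mathcal B&\succeq4s'^2+2|p'|^2+2|\sigma|^2+6|p|^2-\tfrac{57}2s^2\\
&\equiv2\bigl|\sigma-p'-\tfrac32p\bigr|^2+\tfrac32(s^2+|p|^2).
\end{aligned}
\end{equation}
Add (\ref{B1}) to thirteen times (\ref{B2}) and restore the omitted terms. This gives
\[
14\mathcal B\succeq\mathcal G+s^2+|p|^2-C_*|D\ell|\E_0,
\]
with $C_*$ independent of $\Lambda$. For large $\Lambda$, the lemma follows with $\E_0$ in place of $\E$.

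By (\ref{damp}) and (\ref{ibp}), $|DU|^2+|V|^2\preceq C\E_0^2$. By Lemma~\ref{field}(c), integration by parts along $e_0$ gives
\[
\beta^2=-20\,e_0(\beta^2)\equiv20\bigl(\dv e_0-e_0(f)\bigr)\beta^2\equiv0,
\]
since $|\dv e_0-e_0(f)|\le2|\theta|+C\delta(1+|Y|)$. Hence $\E^2\preceq C\E_0^2$.
\end{proof}

Together these lemmas give a Hardy inequality in which $e$ and $\nu$ no longer appear.

\begin{lemma}\label{hardy}
Assume (\ref{hyp}) and (\ref{init}). At any time $t\le t_1$, every smooth function $\psi$ with compact support in $\{\alpha>\alpha_0+1\}\subset\widetilde\M$ satisfies
\[
\int|u|^2\psi^2\,d\mu\le C\delta^2\int\bigl(|\nabla\psi|^2-(1-\sqrt\delta)\psi^2\bigr)\,d\mu.
\]
\end{lemma}

\begin{proof}
We may assume $t=t_1$. On the layer, $\N=O(\delta^4)$ by Lemma~\ref{age}(c), and $|\nabla\chi||\nabla\N|=O(\delta^3)$. Apply (\ref{conj}) to $\chi\N$, and use Lemmas \ref{normal} and~\ref{coercive}. Since $\E\le C\delta$, Young's inequality gives
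\[
\frac d{dt}\av\N\le-c\av{\E^2}+C\delta^2\av{\Theta^2}+C\delta^3\mathfrak m.
\]
Choose $C_1$ large and then $\delta$ small. By Lemma~\ref{fisher},
\[
\frac d{dt}\Bigl(\av\N-C_1\delta^2\mathcal I\Bigr)\le C\delta^3\mathfrak m.
\]
The expression in parentheses vanishes at $t_0$, where $\chi=0$. So by (\ref{layer}), at time $t_1$,
\[
\av\N\le C_1\delta^2\mathcal I+C\delta^3|\log\delta|\,\nu(\widetilde\M).
\]
Now $\mathcal I\le7\int\chi\phi^{-1}|\nabla\phi+H\phi e|^2d\mu$, and this integral is subadditive in $\phi$. Let $\eta\to0$ in $\phi=\psi^2+\eta\phi_*$. The lemma follows from
\[
\int|2\nabla\psi+H\psi e|^2\,d\mu=\int\bigl(4|\nabla\psi|^2-(H^2+2H')\psi^2\bigr)\,d\mu
\]
and $H^2+2H'=4+O(\delta)$.
\end{proof}

\section{Long-time existence}

We need a Liouville theorem for the linearization of (\ref{evol}). Its proof is a Gaussian energy estimate of Davies--Gaffney type \cite{Dav}.

\begin{lemma}\label{liou}
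Let $v$ be a divergence-free symmetric $2$-tensor on $\mathbb H^3\times(-\infty,0]$, bounded together with its derivatives, such that
\[
\partial_tv=\Delta v+2v-2(\tr v)g.
\]
Suppose that $\int|v|^2\psi^2\le C\int(|\nabla\psi|^2-\psi^2)$ for all $t\le0$ and $\psi\in C_c^\infty(\mathbb H^3)$. Then $v(\cdot,0)=0$.
\end{lemma}

\begin{proof}
The trace is a bounded ancient solution of $\partial_ty=\Delta y-4y$, so it vanishes. View $v$ as a vector-valued $1$-form, with exterior covariant derivative $d$. The Ricci identity gives $d^*dv=-\Delta v-3v$, and so $\partial_tv=-d^*dv-v$.

Let $\rho$ be the distance from a point, $\tau=1-t$, and $\psi=\exp(-\tau-\rho^2/4\tau)$. Then
\begin{align*}
\frac12\frac d{dt}\int\psi^2|v|^2
&=\int(\psi\,\partial_t\psi-\psi^2)|v|^2-\psi^2|dv|^2-2\psi\,(d\psi\wedge v)\cdot dv\\
&\le\int\bigl(\psi\,\partial_t\psi-\psi^2+|\nabla\psi|^2\bigr)|v|^2=0.
\end{align*}
The hypothesis extends to this $\psi$ by cutting off. Since
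\[
2\psi\sinh\rho=e^{-(\rho-2\tau)^2/4\tau}-e^{-(\rho+2\tau)^2/4\tau},
\]
we have
\[
\int(|\nabla\psi|^2-\psi^2)=4\pi\int_0^\infty\bigl(\partial_\rho(\psi\sinh\rho)\bigr)^2d\rho\le C\tau^{-1/2}.
\]
Thus $\int\psi^2|v|^2$ is nonincreasing and tends to zero as $t\to-\infty$.
\end{proof}

\begin{theorem}\label{long}
There is an absolute constant $\delta_0>0$ such that the following holds. Let $\delta\le\delta_0$, and let $g_0$ be a smooth negatively curved metric on a closed $3$-manifold that satisfies (\ref{init}). Then its cross curvature flow exists for all time, stays negatively curved, and satisfies $w_0<\delta$.
\end{theorem}

\begin{proof}
Consider the maximal negatively curved solution. We first show that $w_0<\delta$ on it. Otherwise there are $\delta_n\to0$ and solutions $g_n$ satisfying (\ref{init}) for which $w_0$ first reaches $\delta_n$ at some point $(x_n,t_n)$.

By Lemma~\ref{age}(c), $\alpha(x_n,t_n)\ge2\alpha_0$, and $\alpha_0=2|\log\delta_n|\to\infty$. By Lemma~\ref{age}(a), each backward parabolic neighborhood of $(x_n,t_n)$ of fixed size eventually lies in $\{\alpha>\alpha_0+1\}$. The universal covers have infinite injectivity radius. So by Lemma~\ref{age}(b), a subsequence of $(\widetilde\M_n,g_n(t_n+t),x_n)$ converges smoothly to static hyperbolic space, and $u_n/\delta_n$ converges to a tensor $v$ with $v(\cdot,0)\ne0$. By (\ref{evol}), the Bianchi identity and Lemma~\ref{hardy}, this tensor satisfies the hypotheses of Lemma~\ref{liou}. That is a contradiction.

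Lemma~\ref{deriv} now holds on the whole interval of existence. Near a finite endpoint, it bounds $\kappa$ above and away from zero, and it bounds all derivatives of curvature. The metrics would then converge smoothly to a negatively curved metric, from which the flow continues by \cite{Buck}. So the solution is immortal.
\end{proof}

\section{Convergence}

Let $g(t)$ be as in Theorem~\ref{long}. By (\ref{ell}) and compactness, $\alpha\ge\alpha_0/2$ on all of $\M^3$ for large $t$. From then on $|\nabla^ju|\le C_j\delta$. We now integrate over $\M^3$ itself. Since $\dv u=0$, Koiso's argument \cite{Koiso} gives
\[
\int|\nabla u|^2\ge\int\nabla_iu_{jl}\nabla_ju_{il}=\int(3+O(\delta))|u|^2-(\tr u)^2.
\]
Together with (\ref{evol}), this yields
\begin{equation}\label{L2}
\begin{aligned}
\frac d{dt}\int|u|^2&\le\int-(2-C\delta)|\nabla u|^2+(4+C\delta)|u|^2-4(\tr u)^2\\
&\le-(2-C\delta)\int|u|^2.
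\end{aligned}
\end{equation}

Let $B$ denote constants that may depend on $g_0$. The injectivity radius is half the length of the shortest noncontractible loop, so it is at least $B^{-1}e^{-C\delta t}$. Because $|\nabla u|\le1$, we have $|u|\ge\frac12\max|u|$ on a ball of radius $\frac12\max|u|$. Hence (\ref{L2}) gives $(\max|u|)^5\le Be^{-t}$.

By interpolation on the universal cover, every $\nabla^ju$ decays exponentially. So $g(t)$ converges smoothly to a metric with $P=g$, that is, to a hyperbolic metric. The errors $C\delta$ in (\ref{L2}) are really $O(\max|u|)$, which tends to zero. Interpolating once more, we get convergence at every exponential rate less than $1$.

The solution of (\ref{flow}) with initial value $g_0$ is
\[
(1-e^{-4t})^{1/2}\,g\bigl(t+\tfrac14\log(1-e^{-4t})\bigr),
\]
and it has the same limit and rates. A pointwise $(1+\varepsilon)$-pinched metric has $w_0<2\varepsilon$, so it satisfies (\ref{init}) with $\delta=(2\varepsilon)^{1/(1+4A)}$. Taking $\gamma=1/(2+8A)$, we have proved our main result.

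\begin{theorem}\label{main}
There are absolute constants $\varepsilon_0,\gamma>0$ with the following property. Let $\M^3$ be a closed manifold, and let $g_0$ be a smooth metric of negative sectional curvature that is pointwise $(1+\varepsilon)$-pinched, where $0<\varepsilon\le\varepsilon_0$. Then the solution of the normalized cross curvature flow (\ref{flow}) starting at $g_0$ exists for all $t\ge0$ and remains negatively curved and pointwise $(1+\varepsilon^\gamma)$-pinched. It converges to a metric of constant curvature $-1$, with error $O(e^{-\omega t})$ in $C^j$ for every $j$ and every $\omega<1$, the implied constant depending on $g_0$, $j$ and $\omega$.
\end{theorem}

\begin{remark}
The hypothesis allows $\max\kappa/\min\kappa$ to be arbitrarily large. A cusp metric $dr^2+h(r)^2g_{T^2}$ has curvatures $-\lambda^2$ and $-\lambda^2-\lambda'$, where $\lambda=h'/h$. By letting $\lambda$ vary slowly in the cusp of a one-cusped hyperbolic manifold, one can pass to any other constant negative curvature. A sufficiently long Dehn filling then closes the cusp with as little loss of pinching as desired \cite{CL}.
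\end{remark}

\appendix
\section{Doubly warped products}

Consider a metric $dr^2+h_1(r)^2dx_1^2+h_2(r)^2dx_2^2$ with $e=\partial_r$. Then $U=\operatorname{diag}(\lambda,\mu)$, where $\lambda=h_1'/h_1$ and $\mu=h_2'/h_2$, and
\[
P=\operatorname{diag}(a,P_1,P_2)=\operatorname{diag}(\lambda\mu,\ \mu'+\mu^2,\ \lambda'+\lambda^2).
\]
On functions of $r$ one has $\Box\varphi=a\varphi''+(P_1\lambda+P_2\mu)\varphi'$. Let $\partial_t$ denote the variation in the direction $2k$, with primes always denoting arclength derivatives. Then
\[
\partial_t\lambda=(aP_2)'-(P_1P_2-1)\lambda
=a\lambda''+\mu\lambda'^2+a(3\lambda-\mu)\lambda'+\lambda(1-a^2),
\]
and symmetrically for $\mu$.

Put $q=\log(\lambda/\mu)$, so that $z=\log\lambda\mu$ and $F=2\cosh q-2$. Let $\approx$ denote equality up to terms at least quadratic in $z$ and the $r$-derivatives of $q$ and $z$. In the coefficients of linear terms we may set $\lambda\mu=1$, so that $F=(\lambda-\mu)^2$ and $dF/dq=(\lambda-\mu)H$. We find
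\[
(\partial_t-\Box)q\approx2(\lambda-\mu)z',\qquad(\partial_t-\Box)z\approx2(\lambda-\mu)q'-4z.
\]
Consequently
\begin{gather*}
(\partial_t-\Box)F\approx2FHz',\qquad(\partial_t-\Box)F'\approx2FHz'',\\
(\partial_t-\Box)z'\approx\frac2HF''-4z'.
\end{gather*}
Expanding the definition of $\N$ gives
\begin{align*}
\N&\approx F+(2\lambda^2+\mu^2-3)\frac{\lambda'}{\lambda^2}+(2\mu^2+\lambda^2-3)\frac{\mu'}{\mu^2}\\
&\approx F+\frac{FH}2z'+\frac{2-F}{2H}F'.
\end{align*}
When $\partial_t-\Box$ is applied, the two multiples of $z'$ cancel. This is essential, because (\ref{small}) does not control such a term. What remains is
\begin{equation}\label{warp}
(\partial_t-\Box)\N\approx FF''+F(2-F)z''.
\end{equation}

\end{document}
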